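\documentclass[10pt,a4paper]{amsart}
\usepackage[a4paper,top=3.5cm,bottom=3cm,left=2.5cm,right=2.5cm]{geometry}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,mathtools,enumitem,hyperref}
\allowdisplaybreaks

\theoremstyle{plain}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}[lemma]{Proposition}
\newtheorem{theorem}[lemma]{Theorem}
\theoremstyle{definition}
\newtheorem{definition}[lemma]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[lemma]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\eps}{\varepsilon}
\newcommand{\loc}{\mathrm{loc}}
\newcommand{\pt}{\partial_t}
\newcommand{\dd}{\,\mathrm{d}}
\newcommand{\norm}[1]{\lVert#1\rVert}
\newcommand{\skal}[1]{\langle#1\rangle}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cO}{\mathcal{O}}
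\newcommand{\one}{\mathbf{1}}
\DeclareMathOperator{\dive}{div}
\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator*{\esssup}{ess\,sup}

\title[Low Mach number limit with discontinuous entropy]{Navier--Stokes flows with discontinuous entropy: The low Mach number limit of weak solutions for large ill-prepared data}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We justify the low Mach number limit from the compressible Navier--Stokes equations with entropy transport to the inhomogeneous incompressible Navier--Stokes equations. We treat finite-energy weak solutions with large, ill-prepared data. The entropy is merely bounded, and its oscillation does not vanish with the Mach number. In the plane, if the initial entropy is constant outside a bounded set, we prove convergence for all times to the unique Leray--Hopf solution. It holds in the energy norm once the radiated sound is subtracted. In space, the same is true in the absence of trapped acoustic modes for as long as the limit is regular. If the entropy takes finitely many values, a subsequence converges for all times to a weak solution. The main tool is the relative energy method with $W^{-1,p}$-stability of the density along a non-Lipschitz flow.
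\end{abstract}

\maketitle

\section{Introduction}

\subsection{Notion of solution and main results}

This paper concerns the limit $\eps\to0$ in the \emph{compressible Navier--Stokes equations with entropy transport},
\begin{equation}\label{eq:cns}
\begin{cases}
\pt\rho+\dive(\rho u)=0,\\
\pt(\rho u)+\dive(\rho u\otimes u)+\dfrac1{\gamma\eps^2}\nabla(\rho^\gamma e^{S})=\Delta u+\kappa\nabla\dive u,\\
\pt(\rho S)+\dive(\rho Su)=0,
\end{cases}
\qquad (t,x)\in(0,\infty)\times\R^d .
\end{equation}
The unknowns are the \emph{density} $\rho$, the \emph{velocity} $u$ and the \emph{entropy} $S$, and $\eps$ is the \emph{Mach number}. We assume $d\in\{2,3\}$, $\gamma>d/2$ and $\kappa\ge0$, and the shear viscosity is normalized to one. As in \cite{Lions2}, heat conduction and viscous heating are neglected. We use the variables
\[
Z\coloneqq\rho e^{S/\gamma},\qquad a\coloneqq e^{-S/\gamma},
\]
so that $\rho=aZ$ and the pressure is $Z^\gamma/\gamma$. Formally, $Z\to1$ as $\eps\to0$, while $a$ keeps its variations. One therefore expects \cite{Lions1,Lions2} that $(\rho,u)$ tends to a solution $(r,U)$ of the \emph{inhomogeneous incompressible Navier--Stokes equations}
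\begin{equation}\label{eq:ins}
\pt r+\dive(rU)=0,\qquad \pt(rU)+\dive(rU\otimes U)-\Delta U+\nabla P=0,\qquad \dive U=0 .
\end{equation}

To write the energy of \eqref{eq:cns}, we set
\[
H(Z)\coloneqq\frac{Z^\gamma-1-\gamma(Z-1)}{\gamma(\gamma-1)},\qquad
\varphi\coloneqq\frac{Z-1}{\eps},\qquad
\pi\coloneqq\frac{\sgn(Z-1)\sqrt{2H(Z)}}{\eps}.
\]
Both $\varphi$ and $\pi$ measure the pressure fluctuation. The energy and the viscous form are
\[
E(t)\coloneqq\frac12\norm{\sqrt\rho u(t)}_2^2+\frac12\norm{\pi(t)}_2^2,\qquad
\cD(u,u')\coloneqq\int_{\R^d}\nabla u:\nabla u'+\kappa\dive u\,\dive u'\dd x,
\]
and $\cD(u)\coloneqq\cD(u,u)$. The initial data are $a_0$, $Z_0^\eps=1+\eps\varphi_0^\eps$ and $u_0^\eps$, and we assume that
\begin{equation}\label{ass:data}
0<c_0\le a_0\le C_0<\infty\ \text{ a.e.},\qquad (u_0^\eps,\varphi_0^\eps)\to(u_0,\varphi_0)\ \text{ in }L^2(\R^d),\qquad \eps\norm{\varphi_0^\eps}_\infty\to0 .
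\end{equation}
Any pair $(u_0,\varphi_0)\in L^2$ can occur. The initial energies $E_0^\eps$ converge to $E_0\coloneqq\frac12\int a_0|u_0|^2+|\varphi_0|^2\dd x$.

\begin{definition}[Finite-energy weak solution]\label{def:weak}
A triple $(Z,a,u)$, with $\rho=aZ$, is a \emph{finite-energy weak solution} of \eqref{eq:cns} if:
\begin{enumerate}[label=(\roman*)]
\item $Z\ge0$, $c_0\le a\le C_0$, $u\in L^2_\loc([0,\infty);H^1(\R^d))$ and $E\in L^\infty(0,\infty)$.
\item The momentum equation holds in the sense of distributions with initial value $a_0Z_0^\eps u_0^\eps$. For every $\beta\in C(\R)$, so does
\begin{equation}\label{eq:beta}
\pt(Z\beta(a))+\dive(Z\beta(a)u)=0,\qquad Z\beta(a)|_{t=0}=Z_0^\eps\beta(a_0).
\end{equation}
\item For almost every $t>0$, we have $E(t)+\int_0^t\cD(u)\dd s\le E_0^\eps$.
\end{enumerate}
\end{definition}

\begin{remark}
Condition \eqref{eq:beta} is the renormalized form of the mass and entropy equations. The existence theory goes back to \cite{Lions2}; see also \cite{Michalek} and the complete construction on bounded domains in \cite{MMMNPZ}. We do not address existence here. Our results hold for every family of solutions in the sense of Definition \ref{def:weak}.
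\end{remark}

Sound propagation in a medium of density $a$ is governed by the \emph{acoustic operator}
\[
\cA_a(u,\varphi)\coloneqq(a^{-1}\nabla\varphi,\ \dive u),\qquad D(\cA_a)=\{(u,\varphi)\in L^2:\dive u\in L^2,\ \nabla\varphi\in L^2\}.
\]
It is skew-adjoint on the space $\cH_a$, which is $L^2$ with the norm $\norm{(u,\varphi)}_{\cH_a}^2=\int a|u|^2+|\varphi|^2\dd x$. Its kernel is $L^2_\sigma\times\{0\}$, where the subscript $\sigma$ denotes divergence-free fields. Let $(U_0,0)$ be the $\cH_{a_0}$-orthogonal projection of $(u_0,\varphi_0)$ onto this kernel, and set
\[
\bar E_0\coloneqq\frac12\int_{\R^d}a_0|U_0|^2\dd x,\qquad Y_0\coloneqq(u_0-U_0,\varphi_0),\qquad\text{so that}\quad E_0=\bar E_0+\tfrac12\norm{Y_0}_{\cH_{a_0}}^2 .
\]
The data for \eqref{eq:ins} will be $(a_0,U_0)$. We distinguish two situations.
\begin{itemize}
\item[(W)] The data are \emph{well-prepared}: $Y_0=0$.
\item[(S)] $a_0=1$ outside a ball, and $\cA_{a_0}$ has no nonzero eigenvalue.
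\end{itemize}
The eigenvalue condition in (S) is automatic if $d=2$, and also if $a_0$ is Lipschitz (Lemma \ref{lem:noeig}). Under (S), the acoustic wave issued from $Y_0$ is asymptotic to a free wave with some datum $Y_+$ (Proposition \ref{prop:scatter}). Under (W), we put $Y_+=0$. The \emph{radiated sound} $(W^\eps,\Psi^\eps)$ is the solution with datum $Y_+$ of
\begin{equation}\label{eq:sound}
\pt W+\eps^{-1}\nabla\Psi=(1+\kappa)\Delta W,\qquad \pt\Psi+\eps^{-1}\dive W=0,\qquad W\text{ a gradient}.
\end{equation}

A \emph{Leray--Hopf solution} of \eqref{eq:ins} is a distributional solution with $c_0\le r\le C_0$ and $U\in L^\infty_tL^2_x\cap L^2_t\dot H^1_x$ that satisfies the energy inequality. We write $\dot U\coloneqq\pt U+U\cdot\nabla U$.

\begin{definition}[Regular solution]\label{def:reg}
Let $T<\infty$. A Leray--Hopf solution is \emph{regular} on $[0,T]$ if $U\in C([0,T];L^2)$ and:
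\begin{enumerate}[label=(\roman*)]
\item $U\in L^\infty(\tau,T;H^2)$ and $\dot U\in L^2(\tau,T;H^1)$ for every $\tau\in(0,T)$.
\item $K_0\coloneqq\int_0^Tt\norm{\nabla U}_\infty^2\dd t<\infty$.
\item If $d=2$, then $t\dot U\in L^\infty(0,T;L^2)$ and $t\nabla\dot U\in L^2(0,T;L^2)$. If $d=3$, then $\nabla U\in L^4(0,T;L^2)$ and $t^{3/4}\nabla\dot U\in L^2(0,T;L^2)$.
\end{enumerate}
\end{definition}

In the plane, this is no restriction. The following statement is contained in \cite[Theorem 1.1 and Lemma 2.1]{HSWZ} and \cite[Theorem 1.5]{Skondric}; see also \cite{Danchin24}.

\begin{theorem}\label{thm:known}
Let $d=2$, $0<c_0\le a_0\le C_0$ and $U_0\in L^2_\sigma$. Then \eqref{eq:ins} has exactly one Leray--Hopf solution with data $(a_0,U_0)$, and it is regular on every interval $[0,T]$.
\end{theorem}

For $d=3$, regular solutions exist for a short time if $U_0\in H^1$ \cite{PZZ}. They exist for all times if $U_0\in H^{1/2}$ is small in $\dot H^{1/2}$ \cite[Theorem 1.2]{HSWZ}.

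In the two theorems below, $(Z^\eps,a^\eps,u^\eps)$ is any family of finite-energy weak solutions with data satisfying \eqref{ass:data}.

\begin{theorem}\label{thm:2d}
Let $d=2$ and $\gamma>1$. Assume that $a_0=1$ outside a ball, or that \emph{(W)} holds. Let $(r,U)$ be the Leray--Hopf solution with data $(a_0,U_0)$. Then, for all $0<\tau<T<\infty$, as $\eps\to0$:
\begin{enumerate}[label=(\roman*)]
\item $\rho^\eps\to r$ in $L^1(0,T;L^1_\loc)$ and $u^\eps\to U$ in $L^2(0,T;H^1_\loc)$.
\item Up to the radiated sound, the convergence holds in the energy norm:
\[
\esssup_{t\in(\tau,T)}\Big(\norm{\sqrt{\rho^\eps}(u^\eps-U)-W^\eps}_2^2+\norm{\pi^\eps-\Psi^\eps}_2^2\Big)+\int_0^T\norm{\nabla(u^\eps-U-W^\eps)}_2^2\dd t\to0 .
\]
\end{enumerate}
\end{theorem}

\begin{theorem}\label{thm:3d}
Let $d=3$ and $\gamma>3/2$.
\begin{enumerate}[label=(\alph*)]
\item Assume \emph{(W)} or \emph{(S)}. If \eqref{eq:ins} has a regular solution $(r,U)$ on $[0,T]$ with data $(a_0,U_0)$, then both conclusions of Theorem \ref{thm:2d} hold on $[0,T]$.
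\item Assume that $a_0$ takes finitely many values and that $a_0-1\in L^1$. Then, along a subsequence, $\rho^\eps\to\varrho$ in $L^1_\loc([0,\infty)\times\R^3)$ and $u^\eps\to v$ in $L^2_\loc([0,\infty)\times\R^3)$. The limit $(\varrho,v)$ is a global distributional solution of \eqref{eq:ins} with data $(a_0,U_0)$, and for almost every $t>0$,
\[
\frac12\norm{\sqrt\varrho v(t)}_2^2+\int_0^t\norm{\nabla v}_2^2\dd s\le E_0 .
\]
\end{enumerate}
\end{theorem}

Theorem \ref{thm:2d} needs no smallness, no preparation of the data and no regularity of the entropy. Theorem \ref{thm:3d}(b) covers mixtures of immiscible phases that occupy arbitrary measurable sets, of finite measure except for the ambient one. We do not obtain global convergence for a general entropy in three dimensions, and we prove no rates.

\subsection{Literature overview}

For isentropic flows, the limit of smooth solutions was justified in \cite{KM}, and for ill-prepared data in the whole space in \cite{Ukai}. Weak solutions were treated by Lions and Masmoudi \cite{LM}, by Desjardins and Grenier \cite{DG} and, in bounded domains, in \cite{DGLM}. See \cite{Danchin02} for critical spaces. In all these works the limit density is constant, and so are the coefficients of the acoustic operator.

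With entropy variations of order one, the acoustic operator depends on the solution. Well-prepared smooth data were handled by Schochet \cite{Schochet}. The ill-prepared problem in $\R^d$ was solved by M\'etivier and Schochet \cite{MS01} for the Euler equations and by Alazard \cite{Alazard} for the Navier--Stokes equations. These are the closest predecessors of our theorems. They concern classical solutions in Sobolev spaces of high order, on a time interval determined by those norms. On the torus, the waves cannot escape, and the formal analysis in \cite{BDGL} predicts extra terms in the limit equation; see also \cite{MS03}.

For weak solutions, the theories in \cite{FN} and \cite{FKNZ} require the variations of the temperature or the entropy to vanish with $\eps$. To our knowledge, the limit from \eqref{eq:cns} to \eqref{eq:ins} has been open for weak solutions with ill-prepared data, even if the initial entropy is smooth. System \eqref{eq:ins} with rough density also arises from barotropic flows with large bulk viscosity \cite{DM}, which is a different limit.

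Our main tool comes from the uniqueness theory for \eqref{eq:ins}. Estimates for the difference of two densities in negative Sobolev norms appear in \cite{DW,CSV}. Hao, Shao, Wei and Zhang \cite{HSWZ} discovered that the bound $K_0<\infty$ can replace $\nabla U\in L^1_tL^\infty_x$. \v{S}kondri\'c \cite{Skondric} combined these ideas into a relative energy estimate for Leray--Hopf solutions, and this is the estimate we adapt. Later developments include vacuum patches \cite{SV,Violini} and bounded domains \cite{Wang}.

\subsection{Outline of the paper}

Section \ref{sec:strategy} explains the method. Sections \ref{sec:transport} and \ref{sec:acoustic} collect what is needed on transport and on acoustics. Theorems \ref{thm:2d} and \ref{thm:3d}(a) are proved in Section \ref{sec:main}, and Theorem \ref{thm:3d}(b) in Section \ref{sec:phases}. The appendix contains the scattering argument.

\section{Strategy of proof}\label{sec:strategy}

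\subsection{Relative energy and $W^{-1,p}$-stability}

Let $(\varrho,v)$ be a weak limit of $(\rho^\eps,u^\eps)$. Theorem \ref{thm:known} cannot be applied to it, because acoustic oscillations may leave a Reynolds stress in the momentum equation. The method of \cite{MS01} would remove this stress if $\cA_{\varrho(t)}$ had no nonzero eigenvalues. But $\varrho(t)$ is only measurable, and $\varrho(t)-1$ is not known to have compact support.

We therefore compare the compressible solution directly with $(r,U)$. Besides the usual quadratic term, the relative energy inequality contains
\begin{equation}\label{eq:badterm}
\int_\tau^t\!\!\int_{\R^d}(\rho^\eps-r)\,\dot U\cdot(u^\eps-U)\dd x\dd s .
\end{equation}
Here $\rho^\eps$ is unbounded. However, \eqref{eq:badterm} is linear in $(\rho^\eps,\rho^\eps u^\eps,u^\eps)$, so we can pass to the weak limit in this term alone. The limit density is bounded, and the $W^{-1,p}$-estimate of \cite{Skondric} applies to it. By lower semicontinuity, the result is controlled by the upper limit of the relative energy. This upper limit also controls the Reynolds stress, and the estimate closes.

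\subsection{Removing the sound}

For ill-prepared data, the relative energy starts at $E_0-\bar E_0>0$, and we must show that this excess never feeds the slow motion. On time intervals of length $O(\eps)$, the entropy is froz, to leading order, and scattering theory for $\cA_{a_0}$ describes the solution. Afterwards, the sound is at distance $t/\eps$ from the origin, where a moment bound shows that the entropy is nearly constant. This yields an energy inequality for $u^\eps-W^\eps$ with the sharp constant $\bar E_0$. Spectral information is thus needed at time zero only. Acoustic correctors in relative energy estimates go back to \cite{Masmoudi} in the isentropic case.

\subsection{Finitely many phases}

For Theorem \ref{thm:3d}(b), no regular solution is available, and we use a defect operator in the spirit of \cite{MS01}. Viscosity forces any surviving acoustic mode to have an $H^1$ velocity, much as it removes most modes near a no-slip wall in \cite{DGLM}. We observe that, for a density with finitely many values, such a mode must be irrotational. It then solves a Schr\"odinger equation and has to vanish.

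\section{Some transport theory}\label{sec:transport}

We fix $T<\infty$ and a sequence $\eps\to0$, and we usually drop the index $\eps$. Times are taken outside a null set, so that the energy inequality and the time-integrated weak formulations hold for each member of the sequence. Constants do not depend on $\eps$, which is assumed small.

\subsection{Uniform bounds and weak limits}

Let $\cO=\cO^\eps(t)\coloneqq\{Z(t)\notin[1/2,2]\}$, and let $\one^\eps$ be the indicator function of its complement.

\begin{lemma}\label{lem:bounds}
Uniformly in $t$, and for every $g\in H^1$,
\begin{gather}
\int_\cO(1+\rho)^\gamma\dd x\le C\eps^2,\qquad \norm{\sqrt Z-1}_2+\norm{\varphi-\pi}_1+\norm{\rho u}_{L^1(\cO)}\le C\eps,\label{eq:res}\\
\int_\cO(1+\rho)|g|^2\dd x\le C\eps^{2/\gamma}\norm g_{H^1}^2,\qquad \norm g_2^2\le C\norm{\sqrt\rho g}_2^2+C\eps^{2/\gamma}\norm{\nabla g}_2^2.\label{eq:resH1}
\end{gather}
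In particular, $u$ is bounded in $L^2(0,T;H^1)$, $\one^\eps u$ is bounded in $L^\infty(0,T;L^2)$, and $\norm{\sqrt\rho g}_2\le C\norm g_{H^1}$.
\end{lemma}

\begin{proof}
The energy inequality gives $\int H(Z)\dd x\le C\eps^2$. We have $1+Z^\gamma\le CH(Z)$ on $\cO$. Together with Taylor's formula at $Z=1$, this shows that
\[
(\sqrt Z-1)^2+\big|Z-1-\sgn(Z-1)\sqrt{2H(Z)}\big|\le CH(Z)\qquad\text{for all }Z\ge0 .
\]
These bounds and the Cauchy--Schwarz inequality give \eqref{eq:res}. The first part of \eqref{eq:resH1} follows from H\"older's inequality and the embedding $H^1\subset L^{2\gamma/(\gamma-1)}$. The second follows from the first, since $\rho\ge c_0/2$ outside $\cO$.
\end{proof}

Since $(Z^\gamma-1)/\gamma=Z-1+(\gamma-1)H(Z)$, the equations imply
\begin{equation}\label{eq:scaled}
\pt\varphi+\tfrac1\eps\dive(Zu)=0,\qquad
\pt(\rho u)+\dive(\rho u\otimes u)+\nabla\big(\tfrac1\eps\varphi+\tfrac{\gamma-1}2\pi^2\big)=\Delta u+\kappa\nabla\dive u .
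\end{equation}
For $\xi=(\phi,\psi)\in C_c^\infty(\R^d;\R^d\times\R)$, put $\ell_\xi(t)\coloneqq\int\rho u\cdot\phi+\varphi\psi\dd x$. Then \eqref{eq:scaled} gives
\begin{equation}\label{eq:ell}
\Big|\eps\,\ell_\xi'-\int_{\R^d}\varphi\dive\phi+Zu\cdot\nabla\psi\dd x\Big|\le C_\xi\,\eps\,(1+\norm{\nabla u}_2).
\end{equation}

\begin{lemma}\label{lem:limits}
Along a subsequence, $u\rightharpoonup v$ in $L^2(0,T;H^1)$ and $\rho\to\varrho$ in $L^1(0,T;L^1_\loc)$. Here $v\in L^\infty(0,T;L^2_\sigma)$, $c_0\le\varrho\le C_0$, and $\varrho$ is the renormalized solution of $\pt\varrho+\dive(\varrho v)=0$ with $\varrho(0)=a_0$.
\end{lemma}

\begin{proof}
The statements on weak convergence of $u$ and on $v\in L^\infty L^2$ follow from Lemma \ref{lem:bounds}. Let $b_k\coloneqq Za^k$ for $k=0,1,2$. By \eqref{eq:beta}, the functions $t\mapsto\int b_k\psi\dd x$ are equi-Lipschitz for each $\psi\in C_c^\infty$. Moreover, $\one^\eps b_k$ is bounded in $L^\infty$ and differs from $b_k$ by $O(\eps^2)$ in $L^1$. Hence, along a subsequence, $\one^\eps b_k\to\bar b_k$ weakly-$*$ in $L^\infty$ and strongly in $L^\infty(0,T;H^{-1}_\loc)$.

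By \eqref{eq:res}, it follows that $b_ku\to\bar b_kv$ in the sense of distributions. Thus $\bar b_k$ solves the continuity equation with velocity $v$ and datum $a_0^k$. As $\bar b_0=1$, we get $\dive v=0$. Bounded solutions of this equation are unique and renormalized \cite{DL}, so $\bar b_2=\varrho^2$ with $\varrho\coloneqq\bar b_1$. Expanding the square shows that $Z|a-\varrho|^2\to0$ in $L^1(0,T;L^1_\loc)$. Since $Z\to1$ in the same space, the claim follows.
\end{proof}

\begin{lemma}\label{lem:moment}
If $a_0=1$ outside a ball, then $\int(1+|x|^2)|\rho-Z|\dd x\le C$ on $(0,T)$. In particular, $\rho-1$ is bounded in $L^\infty(0,T;L^1+L^2)$.
\end{lemma}

\begin{proof}
The function $m\coloneqq|\rho-Z|=Z|a-1|$ solves \eqref{eq:beta} and satisfies $m\le C\rho$. We test its equation with $h_R^2$, where $h_R\coloneqq\min\{1+|x|,(R-|x|)_+\}$. This gives
\[
\frac{\mathrm d}{\mathrm dt}\int mh_R^2\dd x\le C\norm{\sqrt\rho u}_2\Big(\int mh_R^2\dd x\Big)^{1/2}.
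\]
We integrate in time and let $R\to\infty$. For the last claim, write $\rho-1=(\rho-Z)+\eps\pi+\eps(\varphi-\pi)$.
\end{proof}

\subsection{$W^{-1,p}$-estimates}

Let $p=4$ if $d=2$ and $p=3$ if $d=3$, so that $\norm g_p^2\le C\norm g_2\norm{\nabla g}_2$. Let $p'$ be the conjugate exponent. The next result is the estimate of \cite{Skondric}, whose flow bound and Hardy-type inequality originate in \cite{HSWZ}. We include the proof, since $(\varrho,v)$ is not assumed to solve a momentum equation.

\begin{proposition}\label{prop:Wminus}
Let $(r,U)$ be a regular solution on $[0,T]$ with $r(0)=a_0$. Let $(\varrho,v)$ be as in Lemma \ref{lem:limits}, and put $V\coloneqq v-U$. For $s\in(0,T]$ and $\psi\in L^1\cap W^{1,p'}$,
\begin{equation}\label{eq:Wminus}
\Big|\int_{\R^d}(\varrho-r)(s)\,\psi\dd x\Big|\le C\,s\,h(s)\norm{\nabla\psi}_{p'},\qquad h(s)\coloneqq\frac1s\int_0^s\Big(\frac s\sigma\Big)^{1/8}\norm{V(\sigma)}_p\dd\sigma,
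\end{equation}
where $C=C(C_0,K_0)$. Moreover, for every $t\le T$,
\begin{equation}\label{eq:hardy}
\norm h_{L^4(0,t)}+\sup_{s\le t}s^{1/4}h(s)\le C\norm V_{L^4(0,t;L^p)} .
\end{equation}
\end{proposition}

\begin{proof}
By density, we may take $\psi\in C_c^\infty$. For positive times, $U$ has a measure-preserving bi-Lipschitz flow $X$. For $0<\sigma<s$, the Cauchy--Schwarz and Young inequalities give
\[
\norm{DX(s,\sigma)}_\infty\le\exp\int_\sigma^s\norm{\nabla U}_\infty\dd t\le\exp\sqrt{K_0\ln(s/\sigma)}\le e^{2K_0}(s/\sigma)^{1/8}.
\]
The function $\tilde\psi(\sigma)\coloneqq\psi\circ X(s,\sigma)$ is transported by $U$, and $\norm{\nabla\tilde\psi(\sigma)}_{p'}\le C(s/\sigma)^{1/8}\norm{\nabla\psi}_{p'}$. For $\sigma_0>0$, it is Lipschitz and compactly supported on $[\sigma_0,s]\times\R^d$. We use it as a test function in
\[
\pt(\varrho-r)+\dive((\varrho-r)U)=-\dive(\varrho V).
\]
Since also $(\varrho-r)(\sigma_0)=-\dive\int_0^{\sigma_0}(\varrho v-rU)\dd\sigma$, we obtain
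\[
\int(\varrho-r)(s)\psi\dd x=\int_0^{\sigma_0}\!\!\int(\varrho v-rU)\cdot\nabla\tilde\psi(\sigma_0)\dd x\dd\sigma+\int_{\sigma_0}^s\!\int\varrho V\cdot\nabla\tilde\psi\dd x\dd\sigma .
\]
As $v,U\in L^4(0,T;L^p)$, the first term is $O(\sigma_0^{3/4-1/8})$. Letting $\sigma_0\to0$ proves \eqref{eq:Wminus}.

Next, $h(s)=\int_0^1\theta^{-1/8}\norm{V(s\theta)}_p\dd\theta$. Minkowski's inequality gives the first bound in \eqref{eq:hardy}, with constant $\int_0^1\theta^{-3/8}\dd\theta$. H\"older's inequality gives the second.
\end{proof}

\section{Some acoustic theory}\label{sec:acoustic}

\subsection{Trapped modes and scattering}

\begin{lemma}\label{lem:noeig}
Assume that $a_0=1$ outside a ball. If $d=2$, or if $a_0$ is Lipschitz, then \emph{(S)} holds.
\end{lemma}

\begin{proof}
Let $(u,\varphi)$ be an eigenvector with eigenvalue $i\omega\ne0$. Then $\varphi\in H^1$ solves $\dive(a_0^{-1}\nabla\varphi)+\omega^2\varphi=0$. By Rellich's lemma, an $L^2$ solution of the Helmholtz equation outside a ball vanishes there. A solution of the above equation that vanishes on an open set vanishes identically. This holds for bounded measurable coefficients if $d=2$ \cite{Alessandrini}, and for Lipschitz coefficients in any dimension \cite{GL}. Hence $\varphi=0$ and $u=0$.
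\end{proof}

The following fact is of classical type. We prove it in Appendix \ref{app}, as our coefficient is only measurable.

\begin{proposition}\label{prop:scatter}
Assume \emph{(S)}. There is $Y_+\in(\ker\cA_1)^\perp\subset L^2$ such that
\[
\lim_{\theta\to\infty}\norm{e^{-\theta\cA_{a_0}}Y_0-e^{-\theta\cA_1}Y_+}_2=0,\qquad \tfrac12\norm{Y_+}_2^2=E_0-\bar E_0 .
\]
\end{proposition}

\subsection{Dispersion}

Given $\delta>0$, we choose a real $\tilde Y\in(\ker\cA_1)^\perp$ with Fourier transform in $C_c^\infty(\R^d\setminus\{0\})$ and $\norm{\tilde Y-Y_+}_2\le\delta$. Under (W), we take $\tilde Y=0$. From now on, $(W,\Psi)$ denotes the solution of \eqref{eq:sound} with datum $\tilde Y$. It satisfies
\begin{equation}\label{eq:soundenergy}
\frac12\norm{(W,\Psi)(t)}_2^2+\int_0^t\cD(W)\dd s=\frac12\norm{\tilde Y}_2^2 .
\end{equation}
The same identity shows that $(W,\Psi)$ is $O(\delta)$-close to $(W^\eps,\Psi^\eps)$ in $L^\infty L^2$, and that $\nabla W$ is $O(\delta)$-close to $\nabla W^\eps$ in $L^2L^2$.

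\begin{lemma}\label{lem:disp}
For each multi-index $\alpha$ and $t\le T$, we have $\norm{\partial^\alpha(W,\Psi)(t)}_2\le C$ and
\[
|\partial^\alpha(W,\Psi)(t,x)|\le\frac{C}{(1+t/\eps)^{1/2}}\min\Big\{1,\frac{1+|x|}{1+t/\eps}\Big\},
\]
where $C$ depends on $\tilde Y$. For fixed $L$, $(W,\Psi)(\eps L)\to e^{-L\cA_1}\tilde Y$ in the Schwartz class.
\end{lemma}

\begin{proof}
Put $\nu\coloneqq1+\kappa$ and $\theta\coloneqq t/\eps$. At the frequency $k$, system \eqref{eq:sound} is a $2\times2$ system with eigenvalues
\[
-\tfrac\nu2|k|^2\pm\tfrac i\eps\omega_\eps(|k|),\qquad \omega_\eps(\lambda)\coloneqq\lambda\sqrt{1-\eps^2\nu^2\lambda^2/4}.
\]
On the Fourier support of $\tilde Y$, the eigenprojections and $\omega_\eps$ converge smoothly as $\eps\to0$, and $\omega_\eps'\ge3/4$. This proves the $L^2$ bound and the last claim.

It also shows that $\partial^\alpha(W,\Psi)$ is a sum of two integrals $\int e^{ix\cdot k\pm i\theta\omega_\eps(|k|)}g(k)\dd k$, with $g$ in a bounded subset of $C_c^\infty(\R^d\setminus\{0\})$. If $|x|\le\theta/2$, the gradient of the phase is at least $\theta/4$, and integration by parts gives the bound $C(1+\theta)^{-2}$. For every $x$, stationary phase on the spheres $|k|=\lambda$ gives the bound $C(1+|x|)^{-1/2}$. We use the latter when $|x|\ge\theta/2$.
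\end{proof}

Lemmas \ref{lem:moment} and \ref{lem:disp} imply that, for fixed $\tau>0$ and uniformly in $t\in(\tau,T)$,
\begin{equation}\label{eq:decouple}
\int_{\R^d}|\rho-1|\,|W|\,|g|\dd x\le o(1)\,(\norm g_2+\norm g_\infty).
\end{equation}

\subsection{The initial layer}

\begin{lemma}\label{lem:layer}
For almost every $L>0$ and every Schwartz function $\xi=(\phi,\psi)$,
\[
\ell_\xi(\eps L)\to\skal{e^{-L\cA_{a_0}}(u_0,\varphi_0),\xi}_{\cH_{a_0}} .
\]
\end{lemma}

\begin{proof}
We regard all functions as functions of $\theta=t/\eps\in(0,L)$. By \eqref{eq:beta} and \eqref{eq:res}, $\one^\eps Za^k\to a_0^k$ weakly-$*$ in $L^\infty$ for $k=0,1,2$. Hence $Z|a-a_0|^2\to0$ in $L^1_\loc$. Using \eqref{eq:res} again, we get $\sqrt{Za}\to\sqrt{a_0}$ and $\sqrt{Z/a}\to1/\sqrt{a_0}$ in $L^2(0,L;L^2_\loc)$.

Let $(\sqrt{a_0}u^*,\varphi^*)$ be a weak-$*$ limit of $(\sqrt\rho u,\pi)$ in $L^\infty(0,L;L^2)$, and put $Y^*\coloneqq(u^*,\varphi^*)$. Then
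\[
\rho u=\sqrt{Za}\,\sqrt\rho u\to a_0u^*,\qquad Zu=\sqrt{Z/a}\,\sqrt\rho u\to u^*,\qquad \varphi\to\varphi^*
\]
in the sense of distributions. Let $\xi\in C_c^\infty$. Integrated in $\theta$, the right-hand side of \eqref{eq:ell} is $O(\eps L+\sqrt{\eps L})$. Therefore
\[
\ell_\xi(\eps\theta)\to\skal{(u_0,\varphi_0),\xi}_{\cH_{a_0}}+\int_0^\theta\skal{Y^*,\cA_{a_0}\xi}_{\cH_{a_0}}\dd\theta' ,
\]
and this limit equals $\skal{Y^*(\theta),\xi}_{\cH_{a_0}}$ for almost every $\theta$. Since $C_c^\infty$ is a core for $\cA_{a_0}$, we conclude that $Y^*(\theta)=e^{-\theta\cA_{a_0}}(u_0,\varphi_0)$. Finally, $\rho u$ and $\varphi$ are bounded in $L^1+L^2$, so the convergence extends to Schwartz functions.
\end{proof}

\subsection{An energy inequality without the sound}

\begin{proposition}\label{prop:energy}
Assume \emph{(W)} or \emph{(S)}, and fix $\tau>0$. Uniformly in $t\in(\tau,T)$,
\[
\frac12\norm{\sqrt\rho(u-W)(t)}_2^2+\frac12\norm{(\pi-\Psi)(t)}_2^2+\int_0^t\cD(u-W)\dd s\le\bar E_0+\frac{\delta^2}2+o(1).
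\]
\end{proposition}

\begin{proof}
Under (W), this is the energy inequality. Assume (S), and set
\[
N(t)\coloneqq\int_{\R^d}\rho u\cdot W+\varphi\Psi\dd x+2\int_0^t\cD(u,W)\dd s .
\]
We expand the squares. By the energy inequality, \eqref{eq:soundenergy}, \eqref{eq:res} and \eqref{eq:decouple} with $g=W$, the left-hand side is at most
\[
E_0-N(t)+\tfrac12\norm{\tilde Y}_2^2+o(1).
\]
Since $E_0=\bar E_0+\frac12\norm{Y_+}_2^2$, it suffices to show that $N(t)\to\skal{Y_+,\tilde Y}_{L^2}$ uniformly on $(\tau,T)$.

We test \eqref{eq:scaled} with $(\Psi,W)$. As $W$ is a gradient, $\nu\int u\cdot\Delta W\dd x=-\cD(u,W)$. The two terms $\pm\eps^{-1}\int\varphi\dive W\dd x$ cancel, and we find $N'=I_1+I_2+I_3$, where
\begin{gather*}
I_1\coloneqq\int\rho u\otimes u:\nabla W+\tfrac{\gamma-1}2\pi^2\dive W\dd x,\qquad I_2\coloneqq\nu\int(\rho-1)u\cdot\Delta W\dd x,\\
I_3\coloneqq-\frac1\eps\int(\rho-Z)u\cdot\nabla\Psi\dd x .
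\end{gather*}
We have $|\rho-1|\le|\rho-Z|+|\sqrt Z-1|(\sqrt Z+1)$ and $|\rho-Z|\le C\rho$. Lemmas \ref{lem:bounds} and \ref{lem:moment} thus give $\norm{(\rho-1)u}_1\le C(1+\norm u_2)$. By Lemma \ref{lem:disp},
\[
|I_1|+|I_2|\le C(1+\norm u_2)(1+t/\eps)^{-1/2}\to0\qquad\text{in }L^1(0,T).
\]
For the singular term, the moment bound and the weighted dispersive estimate yield
\[
|I_3|\le\frac C\eps\norm{\sqrt\rho u}_2\Big(\int|\rho-Z|\,|\nabla\Psi|^2\dd x\Big)^{1/2}\le\frac C\eps(1+t/\eps)^{-3/2}.
\]
Hence, for almost every $L>0$,
\begin{equation}\label{eq:N}
\limsup_{\eps\to0}\ \esssup_{t\in(\tau,T)}|N(t)-N(\eps L)|\le CL^{-1/2}.
\end{equation}

It remains to compute $N(\eps L)$. Its viscous part is $O(\sqrt{\eps L})$. Write $(W_L,\Psi_L)\coloneqq e^{-L\cA_1}\tilde Y$. By Lemmas \ref{lem:disp} and \ref{lem:layer},
\[
N(\eps L)\to\skal{(U_0,0)+e^{-L\cA_{a_0}}Y_0,\ (W_L,\Psi_L)}_{\cH_{a_0}} .
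\]
As $L\to\infty$, we have $\norm{(a_0-1)W_L}_2\to0$, so the weight $a_0$ may be replaced by $1$. Moreover, $\int U_0\cdot W_L\dd x=0$. By Proposition \ref{prop:scatter}, the right-hand side therefore tends to $\skal{Y_+,\tilde Y}_{L^2}$. Letting $L\to\infty$ in \eqref{eq:N} finishes the proof.
\end{proof}

\section{Proof of Theorems \ref{thm:2d} and \ref{thm:3d}(a)}\label{sec:main}

By Theorem \ref{thm:known} and Lemma \ref{lem:noeig}, in both theorems $(r,U)$ is regular on $[0,T]$, and (W) or (S) holds. It is enough to prove the conclusions along the subsequence of Lemma \ref{lem:limits}. Fix $\tau\in(0,T)$ and $\delta>0$, and put
\[
w\coloneqq u-U-W,\qquad V\coloneqq v-U,\qquad \cE^\eps\coloneqq\tfrac12\norm{\sqrt\rho w}_2^2+\tfrac12\norm{\pi-\Psi}_2^2 .
\]
For $t\in(\tau,T]$, we define
\[
\cF(t)\coloneqq\limsup_{\eps\to0}\Big(\esssup_{(\tau,t)}\cE^\eps+\int_0^\tau\cD(u-W)\dd s+\int_\tau^t\cD(w)\dd s\Big).
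\]
This is finite by Lemma \ref{lem:bounds}. In what follows, terms $o(1)$ tend to zero as $\eps\to0$ for fixed $\tau$ and $\delta$. Constants $C$ in estimates by $\cF$ are independent of $\tau$ and $\delta$.

By Lemmas \ref{lem:bounds} and \ref{lem:disp}, $w\rightharpoonup V$ in $L^2(\tau,T;H^1)$, and $\one^\eps w\to V$ weakly-$*$ in $L^\infty(\tau,T;L^2)$. Lower semicontinuity and interpolation give
\begin{equation}\label{eq:lsc}
\norm{\nabla V}_{L^2(\tau,t;L^2)}^2+\norm V_{L^4(\tau,t;L^p)}^2\le C\cF(t).
\end{equation}

\smallskip\noindent\textbf{Step 1: The relative energy inequality.}
For a vector field $g$, let $K_g\coloneqq\int\rho(u\cdot g-\frac12|g|^2)\dd x$. If $g$ is smooth, compactly supported and divergence-free, we test the momentum equation with $g$ and the mass equation with $|g|^2/2$. The pressure drops out, and
\begin{equation}\label{eq:Kg}
K_g'=\int\rho(u-g)\cdot(\pt g+u\cdot\nabla g)\dd x-\int\nabla u:\nabla g\dd x .
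\end{equation}
Definition \ref{def:reg} gives $U\in H^1(\tau,T;H^1)$, $U\in L^\infty((\tau,T)\times\R^d)$ and $\nabla U\in L^2(\tau,T;L^\infty)$. We also have $\norm{\sqrt\rho g}_2\le C\norm g_{H^1}$ and $\rho|u|^2\in L^\infty L^1$. Hence \eqref{eq:Kg} extends to $g=U$ on $(\tau,T)$: first to spatial mollifications of $U$ by density, and then to $U$ by dominated convergence.

Since $\dive U=0$ and $\cD(U,W)=0$, we can rewrite this identity as
\[
K_U'=\cD(w)-\cD(u-W)+Q^\eps+L^\eps,
\]
where
\[
Q^\eps\coloneqq\int\rho\,(u-U)\otimes(u-U):\nabla U\dd x,\qquad L^\eps\coloneqq\int\rho(u-U)\cdot\dot U+\nabla(u-U):\nabla U\dd x .
\]
Furthermore,
\[
\cE^\eps=\tfrac12\norm{\sqrt\rho(u-W)}_2^2+\tfrac12\norm{\pi-\Psi}_2^2-K_U+\int\rho\,W\cdot U\dd x .
\]
The last integral is $o(1)$, by \eqref{eq:decouple} and because $\int W\cdot U\dd x=0$. Proposition \ref{prop:energy} now yields, uniformly in $t\in(\tau,T)$,
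\begin{equation}\label{eq:rel}
\cE^\eps(t)+\int_0^\tau\cD(u-W)\dd s+\int_\tau^t\cD(w)\dd s\le\bar E_0-K_U(\tau)+\frac{\delta^2}2-\int_\tau^t(Q^\eps+L^\eps)\dd s+o(1).
\end{equation}

\smallskip\noindent\textbf{Step 2: The initial term.}
We claim that
\begin{equation}\label{eq:alpha}
\alpha(\tau)\coloneqq\limsup_{\eps\to0}\big(\bar E_0-K_U(\tau)\big)_+\to0\qquad\text{as }\tau\to0 .
\end{equation}
Let $\phi\in C_{c,\sigma}^\infty(\R^d)$ with $\norm{\phi-U_0}_2\le1$. By \eqref{eq:Kg}, $|K_\phi(\tau)-K_\phi(0)|\le C_\phi\sqrt\tau$. By the definition of $U_0$,
\[
K_\phi(0)\to\int a_0\big(u_0\cdot\phi-\tfrac12|\phi|^2\big)\dd x=\bar E_0-\frac12\int a_0|U_0-\phi|^2\dd x .
\]
By \eqref{eq:res}, $\norm{\sqrt\rho g}_2\le C\norm g_2+C\eps\norm g_\infty$. This gives $|K_U(\tau)-K_\phi(\tau)|\le C\norm{U(\tau)-\phi}_2+o(1)$. Altogether,
\[
\alpha(\tau)\le C\norm{U_0-\phi}_2+C\norm{U(\tau)-U_0}_2+C_\phi\sqrt\tau .
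\]
We let $\tau\to0$ and then $\phi\to U_0$ to obtain \eqref{eq:alpha}.

\smallskip\noindent\textbf{Step 3: The quadratic term.}
Since $u-U=w+W$,
\[
|Q^\eps|\le C\norm{\nabla U}_2\norm w_4^2+C\norm{\nabla U}_\infty\int_\cO\rho|w|^2\dd x+C\norm W_\infty\norm{\sqrt\rho W}_2\norm{\sqrt\rho\nabla U}_2 .
\]
The last term tends to zero uniformly on $(\tau,T)$, by Lemma \ref{lem:disp} and Definition \ref{def:reg}(i). The function $\int_\cO\rho|w|^2\dd x$ is bounded in $L^\infty(\tau,T)$ and tends to zero in $L^1(\tau,T)$ by \eqref{eq:resH1}. It therefore tends to zero in $L^2(\tau,T)$, and the middle term tends to zero in $L^1(\tau,T)$.

For the first term, the Gagliardo--Nirenberg inequality and \eqref{eq:resH1} give
\[
\norm w_4^2\le C\norm w_2^{2-d/2}\norm{\nabla w}_2^{d/2}\le C(\cE^\eps)^{1-d/4}\norm{\nabla w}_2^{d/2}+o(1)\norm{\nabla w}_2^2 .
\]
Recall that $\nabla U\in L^\infty(\tau,T;L^2)$. By H\"older's inequality, for $\tau\le t_1<t_2\le T$,
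\begin{equation}\label{eq:Q}
\limsup_{\eps\to0}\int_{t_1}^{t_2}|Q^\eps|\dd s\le C\norm{\nabla U}_{L^{4/(4-d)}(t_1,t_2;L^2)}\,\cF(t_2).
\end{equation}

\smallskip\noindent\textbf{Step 4: The density term.}
By \eqref{eq:resH1}, the contribution of $\cO$ to the first part of $L^\eps$ is bounded by $o(1)\norm{\dot U}_{H^1}$. Outside $\cO$, the density is bounded and converges locally in measure. Thus Lemma \ref{lem:limits} allows us to pass to the limit in $\int_\tau^tL^\eps\dd s$. The convergence is uniform in $t$, since $L^\eps$ is bounded in $L^2(\tau,T)$.

As $\dive V=0$, the momentum equation for $U$ gives $\int\nabla V:\nabla U\dd x=-\int r\dot U\cdot V\dd x$. We conclude that
\[
\int_\tau^tL^\eps\dd s\to\int_\tau^tL^0\dd s,\qquad L^0\coloneqq\int_{\R^d}(\varrho-r)\,\dot U\cdot V\dd x .
\]
We apply Proposition \ref{prop:Wminus} with $\psi=\dot U\cdot V$.

If $d=2$, then $\norm{\nabla\psi}_{4/3}\le\norm{\nabla\dot U}_2\norm V_4+\norm{\dot U}_4\norm{\nabla V}_2$. With all norms in time taken over $(t_1,t_2)$,
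\[
\int_{t_1}^{t_2}|L^0|\dd s\le C\norm h_{L^4}\Big(\norm{s\nabla\dot U}_{L^2L^2}\norm V_{L^4L^4}+\norm{s\dot U}_{L^4L^4}\norm{\nabla V}_{L^2L^2}\Big).
\]
Here $s\dot U\in L^4(0,T;L^4)$, by Ladyzhenskaya's inequality and Definition \ref{def:reg}(iii).

If $d=3$, then $\norm{\nabla\psi}_{3/2}\le C\norm{\nabla\dot U}_2\norm{\nabla V}_2$ by Sobolev's inequality, and
\[
\int_{t_1}^{t_2}|L^0|\dd s\le C\sup_{s\le t_2}\big(s^{1/4}h(s)\big)\,\norm{s^{3/4}\nabla\dot U}_{L^2L^2}\norm{\nabla V}_{L^2L^2}.
\]

Let $\Lambda(t_1,t_2)$ be the sum of the norms of $U$ and $\dot U$ that appear in \eqref{eq:Q} and in the relevant one of these two estimates. Put $\eta(\tau)\coloneqq\norm V_{L^4(0,\tau;L^p)}^2$. Combining the above with \eqref{eq:hardy} and \eqref{eq:lsc}, we obtain
\begin{equation}\label{eq:both}
\limsup_{\eps\to0}\int_{t_1}^{t_2}|Q^\eps|\dd s+\int_{t_1}^{t_2}|L^0|\dd s\le C_1\Lambda(t_1,t_2)\big(\cF(t_2)+\eta(\tau)\big),
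\end{equation}
where $C_1$ does not depend on $\tau$ or $\delta$.

\smallskip\noindent\textbf{Step 5: Conclusion.}
All norms in $\Lambda$ are finite on $(0,T)$ and have finite exponents in time. Hence there is an $n$, independent of $\tau$ and $\delta$, and a partition $\tau=t_0<\dots<t_n=T$ with $4C_1\Lambda(t_{j-1},t_j)\le1$ for all $j$. By \eqref{eq:rel} and \eqref{eq:both},
\[
\cF(t_k)\le\delta^2+2\alpha(\tau)+\frac12\sum_{j=1}^k\big(\cF(t_j)+\eta(\tau)\big),\qquad k=1,\dots,n .
\]
We absorb the term $\frac12\cF(t_k)$ and argue by induction to get
\begin{equation}\label{eq:final}
\cF(T)\le2^n\big(2\delta^2+4\alpha(\tau)+n\,\eta(\tau)\big).
\end{equation}
The right-hand side tends to zero as $\tau,\delta\to0$. By \eqref{eq:lsc}, $v=U$, and by \eqref{eq:Wminus}, $\varrho=r$.

Now fix $\tau_0>0$ and take $\tau<\tau_0$. Since $(\sqrt\rho-1)^2\le|\rho-1|$, \eqref{eq:decouple} gives $\norm{(\sqrt\rho-1)W}_2\to0$ uniformly on $(\tau,T)$. Thus the upper limit of the quantity in Theorem \ref{thm:2d}(ii), taken with $\tau_0$, is at most
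\[
C\Big(\cF(T)+\delta^2+\int_0^\tau\norm{\nabla U}_2^2\dd s\Big).
\]
Letting $\tau,\delta\to0$ proves (ii).

For (i), the densities converge by Lemma \ref{lem:limits}. By Lemma \ref{lem:disp}, $W\to0$ in $L^2(0,T;H^1_\loc)$, so (ii) yields the local convergence of $\nabla u$. Finally, \eqref{eq:resH1} gives $\norm w_{L^2(\tau,T;L^2)}^2\le C\cF(T)+o(1)$ and $\norm u_{L^2(0,\tau;L^2)}^2\le C\tau+o(1)$. Together with \eqref{eq:final}, this gives the local convergence of $u$. \qed

\section{Proof of Theorem \ref{thm:3d}(b)}\label{sec:phases}

We use the following theorem of Koch and Tataru \cite{KT}: if $q\in L^{(d+1)/2}(\R^d)$, then $-\Delta+q$ has no positive eigenvalue.

\begin{lemma}\label{lem:rigid}
Let $a>0$ take finitely many values, with $a-1\in L^1(\R^3)$. If $\cA_a(u,\varphi)=i\omega(u,\varphi)$ with $\omega\ne0$ and $u\in H^1$, then $(u,\varphi)=0$.
\end{lemma}

\begin{proof}
The field $au=(i\omega)^{-1}\nabla\varphi$ is a gradient. Hence $\dive(aB)=0$, where $B\in H^1$ is the real or imaginary part of $u_ke_j-u_je_k$. By the commutator lemma of \cite{DL}, for every $\beta\in C^1(\R)$,
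\[
\dive(\beta(a)B)=\big(\beta(a)-a\beta'(a)\big)\dive B .
\]
We choose $\beta$ with $\beta=0$ and $\beta'=1$ at each value of $a$. This gives $\dive B=0$, so $u$ is irrotational. Therefore $\Delta u=\nabla\dive u=-\omega^2au$. Each component of $u$ thus solves $(-\Delta+q)u_j=\omega^2u_j$ with $q=\omega^2(1-a)\in L^1\cap L^\infty$. It follows that $u=0$, and then $\varphi=0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:3d}(b)]
By a diagonal argument, it suffices to work on $(0,T)$. Let $(\varrho,v)$ be given by Lemma \ref{lem:limits}. Since $\varrho$ is a renormalized solution, $\varrho(t)$ takes finitely many values and $\varrho(t)-1\in L^1$. We write $(\cdot,\cdot)$ for the product of $L^2$, $\skal{\cdot,\cdot}_t$ for that of $\cH_{\varrho(t)}$, and $\cA(t)\coloneqq\cA_{\varrho(t)}$.

\smallskip\noindent\textbf{Step 1: The defect operator.}
The sequence $X^\eps\coloneqq(\one^\eps u,\pi)$ is bounded in $L^\infty(0,T;L^2)$. After a further extraction, there are nonnegative symmetric forms $q_t$ on $L^2$, with bounded traces, such that
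\[
(X^\eps,\xi)(X^\eps,\zeta)\to q_t(\xi,\zeta)\qquad\text{weakly-$*$ in }L^\infty(0,T)
\]
for all $\xi,\zeta\in L^2$. By density of simple functions, the convergence persists after integration in time for $\xi,\zeta\in L^2(0,T;L^2)$. Hence $\skal{X^\eps,\xi}_t\skal{X^\eps,\zeta}_t$ converges weakly to $\skal{\Gamma_t\xi,\zeta}_t$, where $\Gamma_t$ is a nonnegative trace-class operator on $\cH_{\varrho(t)}$.

For almost every $t$, we write $\Gamma_t=\sum_k\lambda_k\skal{\cdot,y_k}_t\,y_k$ with $\lambda_k>0$ and orthonormal $y_k=(u_k,\varphi_k)$. Then $q_t(\xi,\xi)=\sum_k\lambda_k(y_k,\xi)^2$.

\smallskip\noindent\textbf{Step 2: Commutation.}
Let $\xi,\zeta\in C_c^\infty$. By \eqref{eq:res}, \eqref{eq:ell} and the strong convergence of $\rho$,
\[
\ell_\xi-\skal{X^\eps,\xi}_t\to0,\qquad \eps\ell_\xi'-\skal{X^\eps,\cA(t)\xi}_t\to0\qquad\text{in }L^2(0,T).
\]
Since $\eps(\ell_\xi\ell_\zeta)'\to0$ in the sense of distributions, we obtain, for almost every $t$,
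\[
\skal{\Gamma_t\cA(t)\xi,\zeta}_t+\skal{\Gamma_t\xi,\cA(t)\zeta}_t=0 .
\]
The domain of $\cA(t)$ does not depend on $t$, and it has a countable dense subset in $C_c^\infty$. So for almost every $t$, this identity holds on the whole domain. It follows that $\Gamma_t$ commutes with the group $e^{\theta\cA(t)}$. Each eigenspace of $\Gamma_t$ with a positive eigenvalue is finite-dimensional and invariant under this group. Its complexification is therefore spanned by eigenvectors of $\cA(t)$.

\smallskip\noindent\textbf{Step 3: No acoustic mode survives.}
Choose an $L^2$-orthonormal sequence of vector fields $\phi_n\in C_c^\infty$ whose span is dense in $H^1$, and let $\xi_{jn}\coloneqq(\partial_j\phi_n,0)$. By \eqref{eq:resH1}, $u-\one^\eps u\to0$ in $L^2(0,T;L^2)$. Bessel's inequality then gives
\[
\int_0^T\sum_{j,n}q_t(\xi_{jn},\xi_{jn})\dd t\le\liminf_{\eps\to0}\int_0^T\norm{\nabla u}_2^2\dd t<\infty .
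\]
Thus, for almost every $t$ and every $k$, we have $\sum_{j,n}(u_k,\partial_j\phi_n)^2<\infty$. This means that $u_k\in H^1$. By Step 2 and Lemma \ref{lem:rigid}, the range of $\Gamma_t$ is contained in $\ker\cA(t)=L^2_\sigma\times\{0\}$.

\smallskip\noindent\textbf{Step 4: Strong convergence.}
Let $\xi=(\phi,0)$ with $\phi\in C_{c,\sigma}^\infty$. By \eqref{eq:ell}, the functions $\ell_\xi$ are equicontinuous, so they converge strongly to $\skal{(v,0),\xi}_t$. By density, for almost every $t$,
\[
\skal{\Gamma_t\xi,\xi}_t=\skal{(v,0),\xi}_t^2\qquad\text{for all }\xi\in\ker\cA(t).
\]
Both sides depend only on the $\cH_{\varrho(t)}$-orthogonal projection of $\xi$ onto the kernel. The identity thus holds for all $\xi\in L^2$, which means that $q_t(\xi,\xi)=((v,0),\xi)^2$.

Consequently, $(u,\phi)\to(v,\phi)$ strongly in $L^2(0,T)$ for every $\phi\in L^2$. Together with the bound in $L^2(0,T;H^1)$ and Rellich's compactness theorem, this gives $u\to v$ in $L^2(0,T;L^2_\loc)$. By \eqref{eq:resH1}, $\rho u\otimes u\to\varrho v\otimes v$ in $L^1(0,T;L^1_\loc)$.

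We can now pass to the limit in the momentum equation with divergence-free test fields $\phi$. The initial term tends to $\int a_0u_0\cdot\phi(0)\dd x=\int a_0U_0\cdot\phi(0)\dd x$. The energy bound follows by lower semicontinuity.
\end{proof}

\appendix

\section{Proof of Proposition \ref{prop:scatter}}\label{app}

We follow the limiting absorption argument of Eidus \cite{Eidus} and Kato's theory of smooth operators. Write $\cA\coloneqq\cA_{a_0}$. Fix a ball $B$ and $\chi\in C_c^\infty(B)$ with $\chi=1$ near the support of $a_0-1$. Let $I\subset\R\setminus\{0\}$ be compact and symmetric.

\smallskip\noindent\textbf{Step 1: A resolvent bound.}
We claim that $\one_B(\cA+z)^{-1}\one_B$ is uniformly bounded for $\operatorname{Im}z\in I$ and $0<|\operatorname{Re}z|\le1$. Suppose not. Then there are $z_n\to i\omega\ne0$, with real parts of a fixed sign, and $Y_n=(u_n,\varphi_n)$ such that
\[
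\norm{Y_n}_{L^2(B)}=1,\qquad (\cA+z_n)Y_n=(f_n,g_n)\to0\ \text{ in }L^2,
\]
where $f_n$ and $g_n$ vanish outside $B$. We have $z_nu_n=f_n-a_0^{-1}\nabla\varphi_n$ and
\begin{equation}\label{eq:helm}
-\dive(a_0^{-1}\nabla\varphi_n)+z_n^2\varphi_n=z_ng_n-\dive f_n .
\end{equation}
In particular, $\varphi_n$ is bounded in $H^1(B)$. Hence $(-\Delta+z_n^2)((1-\chi)\varphi_n)$ is bounded in $H^{-1}$ and supported in $\overline B$. On such distributions, $(-\Delta+z_n^2)^{-1}$ converges, as a map into $H^1_\loc$, to the outgoing or the incoming Helmholtz resolvent.

So a subsequence of $\varphi_n$ converges weakly in $H^1_\loc$ to a solution $\varphi$ of $\dive(a_0^{-1}\nabla\varphi)+\omega^2\varphi=0$ that satisfies a Sommerfeld radiation condition. Since $a_0$ is real, Green's formula shows that $\operatorname{Im}\int\bar\varphi\,\partial_n\varphi=0$ on large spheres. By Rellich's uniqueness theorem, $\varphi$ has compact support. By (S), $\varphi=0$.

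Thus $\varphi_n\to0$ in $L^2_\loc$. Caccioppoli's inequality for \eqref{eq:helm} gives $\nabla\varphi_n\to0$ in $L^2(B)$. Then $Y_n\to0$ in $L^2(B)$, a contradiction.

\smallskip\noindent\textbf{Step 2: Local decay.}
By \cite[Theorem XIII.30]{RS}, the resolvent bound implies
\begin{equation}\label{eq:kato}
\int_\R\norm{\one_Be^{-\theta\cA}Y}_2^2\dd\theta\le C_I\norm Y_2^2
\end{equation}
whenever the spectral support of $Y$ with respect to $i\cA$ lies in $I$. The same holds for $\cA_1$. Fix such a $Y$, and put $Y(\theta)\coloneqq e^{-\theta\cA}Y$. Since $Y'(\theta)$ is bounded, \eqref{eq:kato} also gives $\one_BY(\theta)\to0$ in $L^2$ as $\theta\to\infty$.

\smallskip\noindent\textbf{Step 3: The wave operator.}
Let $J\coloneqq1-\chi$. Then $\cA_1J-J\cA$ is multiplication by a bounded matrix supported in $B$. Choose a real $F\in C_c^\infty(\R\setminus\{0\})$ with $F=1$ on $I$. We differentiate in $\theta$ and apply \eqref{eq:kato} for $\cA_1$. For every $X\in L^2$ and $\theta_1<\theta_2$, this gives
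\[
\Big|\Big[\big(F(i\cA_1)e^{\theta\cA_1}JY(\theta),X\big)\Big]_{\theta_1}^{\theta_2}\Big|\le C\norm X_2\Big(\int_{\theta_1}^\infty\norm{\one_BY(\theta)}_2^2\dd\theta\Big)^{1/2}.
\]
Hence $F(i\cA_1)e^{\theta\cA_1}JY(\theta)$ converges in $L^2$ to some $\Omega Y\in(\ker\cA_1)^\perp$.

Next, Duhamel's formula and Step 2 show that $(Je^{-s\cA}-e^{-s\cA_1}J)Y(\theta)\to0$ as $\theta\to\infty$, for each $s\in\R$. By Fourier inversion and dominated convergence,
\[
(1-F(i\cA_1))JY(\theta)=\big(JF(i\cA)-F(i\cA_1)J\big)Y(\theta)\to0 .
\]
Since $\chi Y(\theta)\to0$, we conclude that $\norm{Y(\theta)-e^{-\theta\cA_1}\Omega Y}_2\to0$. As $a_0=1$ outside $B$, we also get $\norm{\Omega Y}_2=\lim\norm{Y(\theta)}_2=\norm Y_{\cH_{a_0}}$.

As $I$ varies, the vectors $Y$ considered here are dense in $(\ker\cA)^\perp$. Both conclusions therefore extend to $Y_0$, and we set $Y_+\coloneqq\Omega Y_0$. \qed

\end{document}
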